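\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\ep}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tv}{d_{\mathrm{TV}}}
\newcommand{\toP}{\xrightarrow{\P}}
\newcommand{\tost}{\xrightarrow{\mathrm{st}}}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\begin{document}

\title{Stable and local limits of sums of Rademacher multiplicative functions: Stein's equation with a random variance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the limit law of the partial sums of a Rademacher random multiplicative function. Divided by $\sqrt x\,(\log\log x)^{-1/4}$, they converge stably to a mixed Gaussian variable whose variance is an integral against a critical multiplicative chaos. We prove the same for the completely multiplicative model, together with joint limits, a self-normalized central limit theorem and a local limit theorem. The proof solves Stein's equation with a random variance and resamples the sign of each prime $p$ at a rate proportional to $\log p$.
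\end{abstract}

\section{Introduction}

This paper identifies the limiting distribution of the partial sums of a multiplicative function with random signs. Let $(\ep_p)$ be independent uniform signs indexed by the primes, and put
\[
f(n):=\mu^2(n)\prod_{p\mid n}\ep_p,\qquad f^*(n):=\prod_{p^a\| n}\ep_p^a,
\]
where $\mu^2$ is the indicator of the squarefree integers. The \emph{Rademacher function} $f$ was introduced by Wintner \cite{Win} in 1944 as a model for the M\"obius function. The \emph{extended Rademacher function} $f^*$ plays the same role for the Liouville function and for real characters. We study
\[
S_1(x):=\sum_{n\le x}f(n),\qquad S_2(x):=\sum_{n\le x}f^*(n)\qquad\text{as }x\to\infty .
\]

Gaussian limits are known when the range of summation is thinned out. Hough \cite{Hou} and Harper \cite{H13} treated integers with few prime factors. Chatterjee and Soundararajan \cite{CS} treated short intervals by Stein's method, and the recent papers \cite{HSX,ZZ} find the proper normalization in longer intervals. The full sum behaves differently. Harper showed that $S_1(x)$, divided by its standard deviation, is not asymptotically standard normal \cite{H13}, and later that $\E|S_1(x)|$ has order $\sqrt x(\log\log x)^{-1/4}$ \cite{H20}. The second paper traces the extra factor to critical multiplicative chaos. The low moments of $S_2$ are studied by Atherfold, Gerspach and Hamdan \cite{AGH}.

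The closest earlier work concerns the Steinhaus model, in which the signs are replaced by uniform points of the unit circle. Gorodetsky and Wong \cite{GW1,GW2} obtained mixed Gaussian limits for twisted Steinhaus sums, and Hardy \cite{Har} did so for the sum over integers with a large prime factor; see also \cite{HKK} on the chaos measures involved. In \cite{GW3}, Gorodetsky and Wong found the limit of the full Steinhaus sum, using the martingale central limit theorem. The Rademacher case is recorded as open by Harper, Soundararajan and Xu \cite{HSX}, and we know of no limit theorem for either $S_1$ or $S_2$.

We settle both cases in Theorem \ref{main}, and sharpen the answer to a local limit theorem in Theorem \ref{local}. The method comes from the work of Amorino, Jaramillo and Podolskij \cite{AJP} on high-frequency statistics of L\'evy processes. They solve Stein's equation with a random variance that is built from the same noise as the statistic. They then resample a small piece of the noise and show that the resulting change of the variance is negligible. Two additions make this idea work here. The first is a choice of resampling rates. By Chebyshev's identity $\log n=\sum_{p\mid n}\log p$ for squarefree $n$, the sum $S_1(x)$ is nearly an eigenfunction of the dynamics that refreshes $\ep_p$ at rate $\log p$, so no martingale decomposition is needed. The second is a localization in the variance, since the limit has infinite second moment.

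Section \ref{s:set} describes the limit and states the basic case, and Section \ref{s:main} gives the results in full. Sections \ref{s:stein}--\ref{s:local} prove the three main theorems. The chaos measure is constructed in Section \ref{s:chaos}, with two lemmas deferred to Section \ref{s:tech}.

\subsection*{Notation}
The letter $p$ denotes a prime, and $C,c$ denote positive constants whose values may vary. We write $\F$ for the $\sigma$-algebra of the signs and $N$ for a standard normal variable independent of $\F$. For large $x$,
\[
L:=\log x,\qquad \lambda:=\sqrt{\log L},\qquad \delta:=L^{-3/5}.
\]
If $W$ is a function of the signs, $W^{(p)}$ is its value after $\ep_p$ is reversed, and
\[
E_pW:=\tfrac12(W+W^{(p)}),\qquad D_pW:=\tfrac12\ep_p(W-W^{(p)}).
\]
Neither depends on $\ep_p$, and $W=E_pW+\ep_pD_pW$.

\section{Setting and overview}\label{s:set}

Almost surely, the Euler product $F(s):=\prod_p(1+\ep_pp^{-s})$ converges locally uniformly in $\re s>1/2$ \cite{Win}. For $0<\sigma\le e^{-2}$ let $\Lambda_\sigma:=\sqrt{\log(1/\sigma)}$ and
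\[
m_\sigma(dt):=2\sigma\Lambda_\sigma\,|F(\tfrac12+\sigma+\ii t)|^2\,dt .
\]
By Proposition \ref{chaos} below, $m_\sigma$ converges in probability to a random measure $m$ as $\sigma\to0$. We consider three statistics, each with a spectral weight:
\begin{align*}
A_1(x)&:=S_1(x)/\sqrt x, &\psi_1(t)&:=1/(\tfrac14+t^2),\\
A_2(x)&:=S_2(x)/\sqrt x, &\psi_2(t)&:=|\zeta(1+2\ii t)|^2/(\tfrac14+t^2),\\
A_3(x)&:=\textstyle\sum_{n\le x}f(n)/\sqrt n, &\psi_3(t)&:=1/t^2 .
\end{align*}
Almost sure bounds for $A_3$ were obtained in \cite{Ath}. We set $V_l:=\frac1{2\pi}\int_\R\psi_l\,dm$.

\medskip\noindent\textbf{The basic case}

\begin{theo}[Special case of Theorem \ref{main}]
For $l=1,2$ we have $0<V_l<\infty$ almost surely, and
\[
\frac{(\log\log x)^{1/4}}{\sqrt x}\,S_l(x)\longrightarrow\sqrt{V_l}\,N\qquad\text{in distribution.}
\]
\end{theo}

\begin{rem}
In particular $\P(S_l(x)>0)\to1/2$. This holds for $S_2$ although its mean $\lfloor\sqrt x\rfloor$ is larger than the normalization. Unlike the Steinhaus product, $F$ is not stationary in the vertical direction. It is typically very small near $s=1/2$, and we show that this more than compensates for the pole of $\psi_2$ at the origin.
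\end{rem}

\noindent\textbf{Conditions on the kernel}

For a bounded measurable function $k$ vanishing on $(-\infty,0)$, put
\[
Y_k(v):=\sum_{n}\frac{f(n)}{\sqrt n}\,k(v-\log n),\qquad
\hat k(z):=\int_0^\infty e^{-zu}k(u)\,du\quad(\re z>0).
\]
A family $k=k_L$ of real right-continuous kernels satisfies \emph{Hypothesis} (K) if the following hold, with $C$ independent of $L$.
\begin{itemize}
\item[(K1)] $|k(u)|\le Ce^{-\delta u}$ for $u\ge0$.
\item[(K2)] The total variation of $k$ on $(-\infty,L]$ is at most $CL$, and $|k(u)-k(u')|\le C(u-u'+e^{-u'/2})$ for $0\le u'\le u$.
\item[(K3)] $|\hat k(\sigma+\ii t)|\le C\log(2+|t|)/|\sigma+\ii t|$ for $0<\sigma\le1$. As $L\to\infty$ and $\sigma\to0$, the function $|\hat k(\sigma+\ii t)|^2$ converges to some $\psi(t)$, locally uniformly in $t\ne0$.
\end{itemize}

Every positive integer is uniquely a squarefree number times a square. Hence $A_l(e^v)=Y_{\kappa_l}(v)$, where for $u\ge0$
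\[
\kappa_1(u)=e^{-u/2},\qquad \kappa_2(u)=e^{-u/2}\lfloor e^{u/2}\rfloor,\qquad \kappa_3(u)=1 .
\]
The last two kernels do not decay, so we damp them. Let $\kappa_0(u):=(1-e^{-\delta u})\one_{u\ge0}$ and
\[
\tilde\kappa_1:=\kappa_1,\qquad \tilde\kappa_2:=\kappa_2-\kappa_0,\qquad\tilde\kappa_3:=\kappa_3-\kappa_0 .
\]
On $[0,\infty)$ we have $\tilde\kappa_3(u)=e^{-\delta u}$ and $|\tilde\kappa_2(u)-e^{-\delta u}|\le e^{-u/2}$. Moreover $\kappa_2$ jumps by $1/n$ at $2\log n$, and $|\kappa_2'|\le1/2$ between jumps. This gives (K1) and (K2) for each $\tilde\kappa_l$. The transforms are
\[
\hat\kappa_0(z)=\frac{\delta}{z(z+\delta)},\quad \hat\kappa_1(z)=\frac1{z+\frac12},\quad
\hat\kappa_2(z)=\frac{\zeta(1+2z)}{z+\frac12},\quad\hat\kappa_3(z)=\frac1z .
\]
The classical bound $|\zeta(1+2z)|\le C(|z|^{-1}+\log(2+|t|))$, for $z=\sigma+\ii t$, then gives (K3) with $\psi=\psi_l$. Consequently, for fixed $a_j\in\R$ and $u_j\ge0$,
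\begin{equation}\label{comb}
k=\sum_{j=1}^da_j\tilde\kappa_l(\cdot-u_j)\quad\text{satisfies (K) with}\quad
\psi(t)=\Big|\sum_{j=1}^da_je^{-\ii tu_j}\Big|^2\psi_l(t).
\end{equation}

\noindent\textbf{Classical tools}

We use the prime number theorem \cite[Chapter 6]{MV} in the form
\begin{equation}\label{pnt}
\sum_{\log p\le v}\frac{\log p}p=v+c_0+O(e^{-c\sqrt v}),\qquad
\sum_{\log p\le v}\frac1p=\log v+c_1+O(e^{-c\sqrt v})
\end{equation}
for $v\ge1$, with real constants $c_0,c_1$. We also use the $L^1$ Berry--Esseen theorem \cite[Chapter 4]{CGS}: a finite sum $\sum_p\alpha_p\ep_p$ with real coefficients can be coupled with a centred Gaussian variable $\gamma$ of the same variance so that
\begin{equation}\label{be}
\E\Big|\sum_p\alpha_p\ep_p-\gamma\Big|\le C\max_p|\alpha_p| .
\end{equation}

\section{Main results}\label{s:main}

\noindent\textbf{A criterion for stable convergence}

We write $Z_n\tost Z$ if $\E[\Phi h(Z_n)]\to\E[\Phi h(Z)]$ for every bounded continuous $h$ and every bounded $\F$-measurable $\Phi$. It suffices to check this when $h$ is a complex exponential.

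\begin{theo}\label{stein}
For each $n$, let $Z_n\in L^2$ and $U_n\ge0$ be finite functions of the signs, and let $\theta_{n,p}\ge0$ be numbers, only finitely many of them nonzero. Put $\Gamma_n(W):=\sum_p\theta_{n,p}(D_pW)^2$. Suppose that $U_n\toP V<\infty$ and that
\begin{itemize}
\item[(a)] $\theta_{n,p}\to0$ for every $p$;
\item[(b)] $\E\big|Z_n-\sum_p\theta_{n,p}\ep_pD_pZ_n\big|\to0$;
\item[(c)] $\sum_p\theta_{n,p}\E\big[|D_pZ_n|^2\wedge|D_pZ_n|^3\big]\to0$;
\item[(d)] $\E\big[\big(|\Gamma_n(Z_n)-U_n|+\Gamma_n(U_n)\big)\one_{U_n\le\tau}\big]\to0$ for every $\tau>0$.
\end{itemize}
Then $Z_n\tost\sqrt V\,N$.
\end{theo}

\begin{rem}
The criterion \cite[Theorem 3.1]{AJP} assumes that $\sup_n\E Z_n^2$ and $\E V$ are finite, and both assumptions fail for our sums. We follow instead the scheme of \cite[Section 5]{AJP}, with $\Gamma_n(U_n)$ measuring the effect of resampling on the variance. Condition (b) is the approximate regression condition from Stein's method of exchangeable pairs \cite{CGS}. For normal approximation with the operators $D_p$, see \cite{NPR}.
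\end{rem}

\noindent\textbf{Limits of the partial sums}

For $z=\sigma+\ii t$ define the weight $\omega_\sigma(t):=|z|^{-29/10}+|z|^{-19/10}$.

\begin{prop}\label{chaos}
There is an $\F$-measurable random Radon measure $m$ on $\R$, almost surely even, non-atomic and of full support, with the following property. Let $\varphi_\sigma$ be deterministic continuous functions with $0\le\varphi_\sigma\le C\omega_\sigma$ that converge to $\varphi$ as $\sigma\to0$, locally uniformly on $\R\setminus\{0\}$. Then $\varphi m$ is almost surely finite, and $\varphi_\sigma m_\sigma\to\varphi m$ in probability for the weak topology of finite measures.
\end{prop}

In particular $0<V_l<\infty$ almost surely.

\begin{theo}\label{main}
Let $l\in\{1,2,3\}$. As $x\to\infty$,
\[
\big((\log\log x)^{1/4}A_l(xe^u)\big)_{u\in\R}\tost\big(\mathcal Z_l(u)\big)_{u\in\R}
\]
in the sense of finite-dimensional distributions. Conditionally on $\F$, the limit is the centred stationary Gaussian process with covariance
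\[
\E[\mathcal Z_l(u)\mathcal Z_l(u')\mid\F]=\frac1{2\pi}\int_\R\cos(t(u-u'))\,\psi_l(t)\,m(dt).
\]
Furthermore,
\begin{equation}\label{meansq}
\frac{\sqrt{\log\log x}}{\log x}\int_1^xA_l(y)^2\,\frac{dy}y\toP V_l .
\end{equation}
\end{theo}

\begin{cor}
\emph{(i)} For $l=1,2,3$,
\[
A_l(x)\Big(\frac1{\log x}\int_1^xA_l(y)^2\,\frac{dy}y\Big)^{-1/2}\tost N .
\]
\emph{(ii)} For $0<q<1$ we have $\E V_1^q<\infty$ and
\[
\E|S_1(x)|^{2q}\sim\E|N|^{2q}\,\E V_1^q\,\Big(\frac{x}{\sqrt{\log\log x}}\Big)^q .
\]
Moreover $\E V_1=\infty$, so the limit $\sqrt{V_1}N$ is not Gaussian.
\end{cor}

\begin{proof}
Stable convergence holds jointly with any sequence that converges in probability, which gives (i). Harper \cite[Theorem 2]{H20} proved that
\[
\E|S_1(x)|^{2q}\asymp\big(x/(1+(1-q)\sqrt{\log\log x})\big)^q
\]
uniformly for $0\le q\le1$ and large $x$. The upper bound at an exponent in $(q,1)$ provides the uniform integrability needed in (ii). The lower bound then gives $\E V_1^q\ge c(1-q)^{-q}$, and hence $\E V_1=\infty$.
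\end{proof}

\noindent\textbf{A local limit theorem}

For $l=1,2$ the parity of $S_l(x)$ is deterministic. Let $\mathbb Z_{l,x}$ be the set of integers of that parity, and let $b_x:=\sqrt x(\log\log x)^{-1/4}$.

\begin{theo}\label{local}
For $l=1,2$, as $x\to\infty$,
\[
\sum_{j\in\mathbb Z_{l,x}}\Big|\P(S_l(x)=j)-\P\big(|b_x\sqrt{V_l}\,N-j|<1\big)\Big|\longrightarrow0 .
\]
\end{theo}

\begin{rem}
We obtain no rate of convergence, because Proposition \ref{chaos} is qualitative. We also make no claim of tightness in a path space.
\end{rem}

\section{Proof of Theorem \ref{stein}}\label{s:stein}

We drop the index $n$. Fix $\xi\in\R$ and a variable $\Phi$ with $|\Phi|\le1$ that depends only on the signs in a finite set $P_0$. By density in $L^1$, it is enough to show that
\begin{equation}\label{goal}
\E[\Phi e^{\ii\xi Z}]\to\E[\Phi e^{-\xi^2V/2}].
\end{equation}
For $v\ge0$ let $g_v(y):=\ii\int_0^\xi e^{\ii ry-v(\xi^2-r^2)/2}\,dr$. Integration by parts in $r$ gives Stein's equation with variance $v$,
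\[
yg_v(y)-vg_v'(y)=e^{\ii\xi y}-e^{-\xi^2v/2}.
\]
Fix $\tau>1$, and put $\chi(v):=1\wedge(\tau-v)_+$ and $H(y,v):=\chi(v)g_v(y)$. The functions $H$, $\partial_yH$ and $\partial_y^2H$ are bounded and vanish for $v\ge\tau$. Also $H$ is Lipschitz in $v$, uniformly in $y$. Evaluating the equation at the random point $(Z,U)$, we get
\begin{equation}\label{steinid}
\E\big[\Phi\chi(U)(e^{\ii\xi Z}-e^{-\xi^2U/2})\big]=\E\big[\Phi\big(ZH(Z,U)-U\partial_yH(Z,U)\big)\big].
\end{equation}
By (b), and because $D_pZ$ does not depend on $\ep_p$,
\begin{equation}\label{ibp}
\E[\Phi ZH(Z,U)]=\sum_p\theta_p\E\big[D_pZ\;D_p(\Phi H(Z,U))\big]+o(1).
\end{equation}
For each fixed $p$, conditions (a) and (c) imply $\theta_p\E[|D_pZ|+|D_pZ|^2]\to0$. So the primes in $P_0$ contribute $o(1)$ both to \eqref{ibp} and to $\E\Gamma(Z)$.

For $p\notin P_0$ the factor $\Phi$ commutes with $D_p$. We pass from $(Z,U)$ to $(Z^{(p)},U)$ and then to $(Z^{(p)},U^{(p)})$. Since $Z-Z^{(p)}=2\ep_pD_pZ$, Taylor's formula gives
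\begin{multline*}
\big|D_p(H(Z,U))-D_pZ\,\partial_yH(Z,U)\big|\\
\le C\big(|D_pZ|\wedge|D_pZ|^2\big)+C|D_pU|\big(\one_{U\le\tau}+\one_{U^{(p)}\le\tau}\big).
\end{multline*}
The first error contributes $o(1)$ to \eqref{ibp} by (c). Reversing $\ep_p$ preserves $\P$, $D_pZ$ and $D_pU$, so the two indicators contribute equally. By the Cauchy--Schwarz inequality and (d), the second error therefore contributes at most
\[
C\,\E[\Gamma(Z)\one_{U\le\tau}]^{1/2}\,\E[\Gamma(U)\one_{U\le\tau}]^{1/2}\le C(\tau+o(1))^{1/2}\,o(1).
\]
Thus the right side of \eqref{steinid} equals $\E[\Phi(\Gamma(Z)-U)\partial_yH(Z,U)]+o(1)$, which tends to zero by (d). As $U\toP V$, it follows that
\[
\limsup_n\big|\E[\Phi(e^{\ii\xi Z}-e^{-\xi^2V/2})]\big|\le2\P(V\ge\tau-1).
\]
Letting $\tau\to\infty$ proves \eqref{goal}. \qed

\section{Proof of Theorem \ref{main}}\label{s:proof}

\subsection{Definitions and preliminary bounds}

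Let $k$ satisfy (K). Write $Y:=Y_k$, $Z:=\sqrt\lambda\,Y(L)$ and $V:=\frac1{2\pi}\int\psi\,dm$. For fixed $0<\beta\le1$ put
\[
I_\beta:=\frac\lambda L\int_0^{\beta L}Y(v)^2\,dv,\qquad
\Pi_\beta:=\frac\lambda L\sum_{(1-\beta)L<\log p\le L}\frac{\log p}p\,Y(L-\log p)^2 .
\]

\begin{prop}\label{kernel}
As $L\to\infty$, we have $Z\tost\sqrt V N$, and both $I_\beta$ and $\Pi_\beta$ converge in probability to $\beta V$.
\end{prop}

We prove this by applying Theorem \ref{stein}, along an arbitrary sequence $L\to\infty$, with
\[
\theta_p:=\frac{\log p}L\one_{p\le x},\qquad U:=\frac{2\lambda}L\int_0^\infty e^{-2v/L}Y(v)^2\,dv .
\]
Condition (a) is clear.

The variables $f(n)$, for squarefree $n$, are orthonormal. The sum of $1/n$ over an interval of unit length in $\log n$ is at most $2$. Hence (K1) gives
\begin{equation}\label{second}
\E Y(v)^2\le C/\delta\qquad(v\in\R).
\end{equation}
Bonami's inequality \cite{Bon} states that $\E(\sum\alpha_nf(n))^4\le(\sum\alpha_n^2\mu^2(n)\prod_{p\mid n}3)^2$. Therefore
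\begin{equation}\label{fourth}
\E Y(v)^4\le C\prod_{p\le x}(1+3/p)^2\le CL^6\qquad(v\le L).
\end{equation}
Collecting the multiples of $p$ gives
\begin{equation}\label{deriv}
D_pY(v)=p^{-1/2}E_pY(v-\log p).
\end{equation}

Finally, let $h$ be any bounded kernel and let $\sigma>0$. Since $\E Y_h(v)^2\le C(1+v)$, the function $e^{-\sigma v}Y_h(v)$ is almost surely in $L^1\cap L^2$, and
\begin{equation}\label{laplace}
\int_0^\infty e^{-zv}Y_h(v)\,dv=F(\tfrac12+z)\,\hat h(z)\qquad(\re z=\sigma).
\end{equation}
Indeed, this is immediate when only the primes up to $y$ are retained. That truncation changes $Y_h(v)$ only for $v>\log y$, and by at most $C\sqrt{1+v}$ in $L^2(\P)$. So we may let $y\to\infty$ for each $z$, and both sides are continuous in $z$.

\subsection{The main identity}

For squarefree $n$ we have $\ep_pD_pf(n)=f(n)\one_{p\mid n}$. By Chebyshev's identity,
\[
Z-\sum_p\theta_p\ep_pD_pZ=\frac{\sqrt\lambda}L\sum_{n\le x}\frac{f(n)}{\sqrt n}(L-\log n)\,k(L-\log n).
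\]
The second moment of the right side is at most
\[
\frac{C\lambda}{L^2}\sum_{j\ge0}(j+1)^2e^{-2\delta j}\le\frac{C\lambda}{L^2\delta^3}=C\lambda L^{-1/5}.
\]
This proves (b). For (c), put $\ell:=L^{1/5}$. By \eqref{pnt} and \eqref{second}--\eqref{deriv},
\begin{align*}
\sum_{\log p\le\ell}\theta_p\E|D_pZ|^2&\le\frac{C\lambda\ell}{L\delta}=C\lambda L^{-1/5},\\
\sum_{\log p>\ell}\theta_p\E|D_pZ|^3&\le C\lambda^{3/2}L^{9/2}\sum_{p>e^\ell}p^{-3/2}.
\end{align*}
Both bounds tend to zero, so (c) holds.

\subsection{Treatment of the variance $U$}

For an integer $r\ge1$ and $\sigma=r/L$, let $\nu_{L,r}(dt):=\frac1{2\pi}|\hat k(\sigma+\ii t)|^2m_\sigma(dt)$. By (K3) and Proposition \ref{chaos}, $\nu_{L,r}$ converges weakly in probability to $\nu:=\frac1{2\pi}\psi m$. This measure is non-atomic and has mass $V$. To prove convergence in probability we may pass to a subsequence, so we assume that $\nu_{L,r}\to\nu$ almost surely for every $r$.

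Let $\rho_L(dy):=\lambda Y(Ly)^2dy$. Plancherel's theorem and \eqref{laplace} give
\[
2r\int_0^\infty e^{-2ry}\rho_L(dy)=\frac{\lambda}{\Lambda_{r/L}}\,\nu_{L,r}(\R)\to V .
\]
The case $r=1$ reads $U=\nu_{L,1}(\R)\to V$. We continue with Karamata's Tauberian argument; Plancherel's theorem and polynomial approximation are combined in a similar way in \cite{GW1,GW3}. The image of $e^{-2y}\rho_L(dy)$ under $y\mapsto e^{-2y}$ is a measure on $[0,1]$. Its moments converge to those of $V/2$ times Lebesgue measure, so it converges weakly to that measure. Integrating $s^{-1}\one_{[e^{-2\beta},1]}(s)$ shows that $\rho_L([0,\beta])\to\beta V$. We have proved
\begin{equation}\label{Uconv}
U\toP V,\qquad I_\beta\toP\beta V .
\end{equation}

Next we bound the effect of resampling on $U$. Write $\nu_L:=\nu_{L,1}$ and $s=\frac12+\frac1L+\ii t$. The sign $\ep_p$ enters the density of $\nu_L$ only through the factor $|1+\ep_pp^{-s}|^2$. Applying $D_p$ to this factor gives $2p^{-1/2-1/L}\cos(t\log p)$, and its reciprocal is $1+O(p^{-1/2})$. Hence
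\[
|D_pU|\le\frac2{\sqrt p}\Big|\int p^{-\ii t}\nu_L(dt)\Big|+\frac{CU}p .
\]
With $Q_L(h):=L^{-1}\sum_{p\le x}p^{-1-\ii h}\log p$, this yields
\[
\Gamma(U)\le C\iint|Q_L(t-t')|\,\nu_L(dt)\nu_L(dt')+\frac{CU^2}L .
\]
By \eqref{pnt} we have $|Q_L|\le C$, and partial summation gives $|Q_L(h)|\le C(|h|+|h|^{-1})/L$. For every $\eta>0$, along the subsequence above,
\[
\limsup\Gamma(U)\le C\,\nu\otimes\nu\{(t,t'):|t-t'|\le\eta\text{ or }|t-t'|\ge1/\eta\}.
\]
Since $\nu$ is finite and non-atomic, the right side tends to zero with $\eta$. Therefore
\begin{equation}\label{GU}
\Gamma(U)\le CU^2,\qquad\Gamma(U)\toP0 .
\end{equation}

\subsection{Analysis of $\Gamma(Z)$}

By \eqref{deriv}, $\Gamma(Z)$ is the sum $\Pi_1$ with $E_pY$ in place of $Y$. The difference $Y(v)-E_pY(v)=\ep_pD_pY(v)$ has $L^2$ norm at most $C(p\delta)^{-1/2}$. So
\begin{equation}\label{GZ}
\E|\Gamma(Z)-\Pi_1|\le\frac{C\lambda}{L\delta}\sum_p\frac{\log p}{p^{3/2}}\le C\lambda L^{-2/5}.
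\end{equation}

To pass from primes to an integral we need the estimate
\begin{equation}\label{modulus}
\E(Y(v)-Y(v'))^2\le CL(\eta+e^{-v'/2}),\qquad 0\le v'\le v\le L,\quad\eta:=v-v'\le1 .
\end{equation}
The left side is at most $\sum_nn^{-1}(k(v-\log n)-k(v'-\log n))^2$. By the second part of (K2), the terms with $n\le e^{v'/2}$ contribute at most $CL(\eta+e^{-v'/4})^2$. In the other terms we bound the square by $C|dk|([v'-\log n,v-\log n])$, where $|dk|$ is the variation measure of $k$. The integers $n>e^{v'/2}$ whose interval contains a given point satisfy $\sum1/n\le\eta+e^{-v'/2}$. The first part of (K2) now gives \eqref{modulus}.

We claim that
\begin{equation}\label{PiI}
\E|\Pi_\beta-I_\beta|\le C\lambda L^{-1/5}.
\end{equation}
Both quantities integrate $\frac\lambda LY(L-u)^2$ over $u\in((1-\beta)L,L]$. One uses Lebesgue measure, and the other puts mass $(\log p)/p$ at $u=\log p$. By \eqref{pnt} and \eqref{second}, removing a piece of length $\ell$ from each end of the range costs $C\lambda\ell/(L\delta)=C\lambda L^{-1/5}$ in $L^1$. Divide the rest into intervals $J$ with lengths between $L^{-3}/2$ and $L^{-3}$. On this range $u\ge\ell$, so \eqref{pnt} gives
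\[
\sum_{\log p\in J}\frac{\log p}p=|J|\,(1+O(1/L)).
\]
Also $L-u\ge\ell$, so \eqref{second} and \eqref{modulus} give
\[
\E|Y(L-u)^2-Y(L-u')^2|\le CL^{-1}\delta^{-1/2}\qquad(u,u'\in J).
\]
Freezing the integrand on each $J$, we find a total error of at most $C\lambda(L^{-1}\delta^{-1/2}+L^{-1}\delta^{-1})$. This proves \eqref{PiI}.

By \eqref{GZ} and \eqref{PiI}, $\E|\Gamma(Z)-I_1|\to0$. Since $I_1\le e^2U/2$, the variable $|I_1-U|+\Gamma(U)$ is bounded on $\{U\le\tau\}$ by \eqref{GU}. It tends to zero in probability by \eqref{Uconv} and \eqref{GU}. Thus (d) holds, and Theorem \ref{stein} gives $Z\tost\sqrt VN$. Together with \eqref{Uconv} and \eqref{PiI}, this proves Proposition \ref{kernel}.

\subsection{Removal of the damping}

Let $T:=Y_{\kappa_0}$, which is a continuous function of $v$. Take $\sigma=1/L$ and $z=\sigma+\ii t$, and note that $|\hat\kappa_0(z)|\le\delta|z|^{-2}$. Fourier inversion in \eqref{laplace} and the Cauchy--Schwarz inequality give
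\begin{align*}
\sup_{v\le L}|T(v)|&\le C\delta\int|F(\tfrac12+z)|\,|z|^{-2}dt\\
&\le C\delta\Big(\int|F(\tfrac12+z)|^2|z|^{-29/10}dt\Big)^{1/2}\Big(\int|z|^{-11/10}dt\Big)^{1/2}.
\end{align*}
Inversion is legitimate because the first integral has finite expectation. The last integral equals $CL^{1/10}$. By Proposition \ref{chaos} with $\varphi_\sigma=\omega_\sigma$, we conclude that
\begin{equation}\label{damp}
\sqrt\lambda\,\sup_{v\le L}|T(v)|\le CL^{-1/20}\Big(\int\omega_\sigma\,dm_\sigma\Big)^{1/2}\toP0 .
\end{equation}

Now $A_l(e^v)-Y_{\tilde\kappa_l}(v)$ equals $0$ for $l=1$ and $T(v)$ for $l=2,3$. Proposition \ref{kernel}, applied to the kernel \eqref{comb}, and \eqref{damp} show that
\[
\sqrt\lambda\sum_ja_jA_l(xe^{-u_j})\tost\Big(\frac1{2\pi}\int\Big|\sum_ja_je^{-\ii tu_j}\Big|^2\psi_l\,dm\Big)^{1/2}N .
\]
The coefficients $a_j$ are arbitrary, so this is the asserted joint convergence at nonpositive times. Other times are reached by multiplying $x$ by a constant. Finally, \eqref{meansq} follows from $I_1\toP V_l$ for $k=\tilde\kappa_l$, from \eqref{damp}, and from the triangle inequality in $L^2[0,L]$. \qed

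\section{Proof of Theorem \ref{local}}\label{s:local}

Let $\Upsilon,\Upsilon'$ be uniform on $[-1,1]$, independent of each other and of everything else. Put $W_x:=(S_l(x)+\Upsilon)/b_x$ and $W:=\sqrt{V_l}N$. The sum in the theorem is at most $2\tv(W_x,W)$, where $\tv$ is the total variation distance between the laws. We first show that small shifts barely change the law of $W_x$.

Condition on the signs with $p\le x^{2/3}$. Then $S_l(x)$ is a constant plus the two independent sums
\[
\Sigma:=\sum_{x^{2/3}<p\le x/2}\ep_pS_l(x/p),\qquad\Sigma':=\sum_{x/2<p\le x}\ep_p .
\]
The second sum has at least $cx/L$ terms, so $\Sigma'+\Upsilon$ has a unimodal density bounded by $C\sqrt{L/x}$. A shift by $a$ therefore moves its law by at most $C|a|\sqrt{L/x}$ in total variation.

Let $s_x^2$ be the conditional variance of $\Sigma$. The coefficients of $\Sigma$ are bounded by $x^{1/3}$. By \eqref{be}, replacing $\Sigma$ with a Gaussian variable of variance $s_x^2$ changes the conditional law of $W_x$ by at most $Cx^{-1/6}\sqrt L$. Consequently
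\[
\sup_{|h|\le\eta}\tv(W_x,W_x+h)\le Cx^{-1/6}\sqrt L+\E[1\wedge(\eta b_x/s_x)].
\]
Moreover,
\[
\frac{s_x^2}{b_x^2}\ge\frac\lambda L\sum_{x^{2/3}<p\le x/2}\frac{\log p}pA_l(x/p)^2\toP\frac{V_l}3 .
\]
Here we used the limit of $\Pi_{1/3}$ for $k=\tilde\kappa_l$, the bound \eqref{damp}, and the fact that the primes in $(x/2,x]$ would contribute only $O(\lambda/L)$. Since $V_l>0$, we obtain
\[
\lim_{\eta\to0}\limsup_{x\to\infty}\tv(W_x,W_x+\eta\Upsilon')=0 .
\]
For fixed $\eta$, the variable $W_x+\eta\Upsilon'$ has density $y\mapsto\P(|W_x-y|<\eta)/(2\eta)$. By Theorem \ref{main} this converges pointwise to the density of $W+\eta\Upsilon'$, and Scheff\'e's lemma gives convergence in total variation. As $W$ has a density, $\tv(W,W+\eta\Upsilon')\to0$ when $\eta\to0$. The triangle inequality completes the proof. \qed

\section{Proof of Proposition \ref{chaos}}\label{s:chaos}

We couple $\log|F|$ with a Gaussian field, as Saksman and Webb \cite{SW} did for the Steinhaus product. Such a coupling is combined with Kahane's inequality in \cite{GW0}. Here the estimates must in addition be uniform as $t\to0$ and $t\to\infty$.

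\subsection{Results on Gaussian chaos}

For a continuous centred Gaussian field $G$, write $M[G](t):=\exp(\sqrt2G(t)-\E G(t)^2)$. We quote three results.

\begin{itemize}
\item[(G1)] Let $G$ be a centred Gaussian field on a bounded open interval, with covariance $\log(1/|t-t'|)$ plus a smooth function. Let $\tilde G_\sigma$ be its convolution with a smooth compactly supported mollifier at scale $\sigma$. On compact subintervals, $\Lambda_\sigma M[\tilde G_\sigma]dt$ converges weakly in probability to a non-atomic measure of full support. See \cite[Section 5]{JSW}, which reduces this to \cite{DRSV1,DRSV2}, and also \cite{Lac}.
\item[(G2)] Let $G_n,\tilde G_n$ be smooth centred Gaussian fields on a compact interval, and let $\alpha_n>0$. Suppose that the difference of their covariances is uniformly bounded, and tends to zero uniformly on $|t-t'|>\eta$ for each $\eta>0$. If $\alpha_nM[\tilde G_n]dt$ converges in law to an almost surely non-atomic measure, then $\alpha_nM[G_n]dt$ converges in law to the same limit \cite[Theorem 1.1]{JS}.
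\item[(G3)] Let $0<q<1$ and $0<\eta\le1/e$. If $G$ is a continuous centred Gaussian field on $[0,1]$ whose covariance is within $C_0$ of $-\log(|t-t'|+\eta)$, then
\[
\E\Big(\int_0^1M[G]\,dt\Big)^q\le C(q,C_0)\,(\log(1/\eta))^{-q/2}.
\]
This is \cite[Corollary 6]{DRSV2} for $\star$-scale invariant fields. The general case follows from Kahane's convexity inequality \cite{Kah}, after adding an independent Gaussian constant to $G$.
\end{itemize}

\subsection{Comparison with a Gaussian field}

From now on $K=2^j$ with $j\ge0$, and $z=\sigma+\ii t$. For a Brownian motion $B$ put
\begin{align*}
F_j(s)&:=\prod_{\log p\le K}(1+\ep_pp^{-s}),\qquad
G^j_\sigma(t):=\sqrt2\int_K^\infty e^{-\sigma v}\cos(tv)\,\frac{dB(v)}{\sqrt v},\\
r_{j,\sigma}(t)&:=\sqrt2\sum_{K<\log p\le2K}\frac{\ep_p\cos(t\log p)}{p^{1/2+\sigma}}-\sqrt2\int_K^{2K}e^{-\sigma v}\cos(tv)\,\frac{dB(v)}{\sqrt v}.
\end{align*}
The integrals are defined pathwise by parts, so $r_{j,\sigma}(t)$ is jointly continuous in $\sigma\ge0$ and $t$. We take $B$ from Lemma \ref{coupling}, and set
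\[
R^j_\sigma:=\sum_{i\ge j}r_{i,\sigma},\qquad\Theta_\sigma:=\sum_{i\ge0}\sup_{|t|\le2^{i+1}}|r_{i,\sigma}(t)| .
\]
Then $|R^j_\sigma(t)|\le\Theta_\sigma$ for $|t|\le2K$. By that lemma, $\E\Theta_\sigma\le C$, and $R^0_\sigma\to R^0_0$ locally uniformly in probability.

Let $\mathcal E(z):=\re\int_1^\infty e^{-zv}dv/v$ for $\re z\ge0$, $z\neq0$. The function $\mathcal E(z)+\log|z|$ is the real part of an entire function, and integration by parts gives $|\mathcal E(z)|\le2/|z|$. In particular
\begin{equation}\label{Ei}
\mathcal E(z)=\log_+(1/|z|)+O(1).
\end{equation}
The covariance of our Gaussian field is
\begin{equation}\label{cov}
\E G^j_\sigma(t)G^j_\sigma(t')=\mathcal E\big(K(2\sigma+\ii(t-t'))\big)+\mathcal E\big(K(2\sigma+\ii(t+t'))\big).
\end{equation}

For $|w|\le2^{-1/2}$ we have
\begin{equation}\label{taylor}
\log|1+w|^2=2\re w-\re w^2+O(|w|^3).
\end{equation}
Partial summation in \eqref{pnt} shows that $\re\sum_{\log p>K}p^{-1-2z}-\mathcal E(2Kz)$ extends continuously to $\re z\ge0$ and is $O((1+|z|)/K)$. Applying \eqref{taylor} to the Euler factors with $\log p>K$, we obtain
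\begin{equation}\label{factor}
\frac{|F(\frac12+z)|^2}{|F_j(\frac12+z)|^2}
=\exp\Big(\sqrt2R^j_\sigma(t)+\E G^j_\sigma(t)^2-\mathcal E(2Kz)+e_j(z)\Big)M[G^j_\sigma](t).
\end{equation}
Here $e_j$ is continuous on $\re z\ge0$, and $|e_j(z)|\le C(1+|z|/K)$. By \eqref{Ei} and \eqref{cov}, it follows that for $1/K\le t\le2K$,
\begin{equation}\label{upper}
|F(\tfrac12+z)|^2\le Ce^{\sqrt2\Theta_\sigma}\Big(1\vee\frac1{K\sigma}\Big)|F_j(\tfrac12+z)|^2M[G^j_\sigma](t).
\end{equation}

\subsection{Convergence away from zero and infinity}

Fix a compact interval $I\subset(0,\infty)$, and let $\pi^j_\sigma:=\Lambda_\sigma M[G^j_\sigma]dt$ on $I$. By \eqref{cov}, the random distribution $G^j_0$ satisfies the hypothesis of (G1) in a neighbourhood of $I$. Let $\pi^j$ be the resulting limit measure. For fixed $j$, both $G^j_\sigma$ and the mollification of $G^j_0$ have covariance $-\log(|t-t'|+\sigma)+O(1)$ on $I$. Both covariances converge to that of $G^j_0$, uniformly away from the diagonal. So (G2) shows that $\pi^j_\sigma\to\pi^j$ in law.

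We upgrade this to convergence in probability by an argument from \cite{JS}. Let $\mathcal B_j$ be the $\sigma$-algebra of the increments of $B$ on $[1,K]$. It is independent of $\pi^j_\sigma$ and $\pi^j$. The field $G^0_\sigma-G^j_\sigma$ is $\mathcal B_j$-measurable and converges uniformly on $I$ to the smooth field $G^0_0-G^j_0$, as do the mollifications of the latter. Hence
\[
\pi^0_\sigma=M[G^0_\sigma-G^j_\sigma]\,\pi^j_\sigma,\qquad\pi^0=M[G^0_0-G^j_0]\,\pi^j,
\]
and $(\Psi,\pi^0_\sigma)\to(\Psi,\pi^0)$ in law for every $\mathcal B_j$-measurable real variable $\Psi$. For continuous $h$ on $I$, the triangle inequality gives
\[
\limsup_{\sigma\to0}\E\big[1\wedge|\pi^0_\sigma(h)-\pi^0(h)|\big]\le2\E\big[1\wedge|\pi^0(h)-\Psi|\big].
\]
Since $\pi^0$ is measurable with respect to $\bigvee_j\mathcal B_j$, the right side can be made arbitrarily small. Thus $\pi^0_\sigma\to\pi^0$ in probability.

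Now use \eqref{factor} with $j=0$. We have $\E G^0_\sigma(t)^2=\mathcal E(2\sigma)+\mathcal E(2z)$, so on $I$
\[
m_\sigma(dt)=2\sigma e^{\mathcal E(2\sigma)}\,|F_0(\tfrac12+z)|^2\,e^{\sqrt2R^0_\sigma(t)+e_0(z)}\,\pi^0_\sigma(dt).
\]
The density here converges uniformly in probability to a positive continuous function. So $m_\sigma$ converges on $I$, weakly in probability, to a non-atomic measure of full support. The limits for different $I$ are consistent, and they are $\F$-measurable because $m_\sigma$ is. As $m_\sigma$ is even, they define an even measure $m$ on $\R\setminus\{0\}$. We put $m(\{0\}):=0$.

\subsection{The contribution of small and large $t$}

It remains to prove that for every $\eta>0$,
\begin{equation}\label{tight}
\lim_{J\to\infty}\limsup_{\sigma\to0}\P\Big(\int_{[0,2^{-J}]\cup[2^J,\infty)}\omega_\sigma\,dm_\sigma>\eta\Big)=0 .
\end{equation}
Indeed, convergence on compact intervals and monotone convergence transfer \eqref{tight} to $\omega_0m$, which is therefore almost surely finite. The convergence of $\varphi_\sigma m_\sigma$ then follows by restricting to $2^{-J}\le|t|\le2^J$ and letting $J\to\infty$.

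Let $j\ge1$ and let $I\subset[1/K,\infty)$ be an interval of length $1/K$. Uniformly in $j$, $I$ and $\sigma$,
\begin{equation}\label{frac}
\E\Big(K\Lambda_\sigma\int_IM[G^j_\sigma]\,dt\Big)^{3/4}\le Cj .
\end{equation}
If $K\le\sigma^{-1/2}$, we rescale $I$ to $[0,1]$. By \eqref{Ei} and \eqref{cov} we may apply (G3) with $\eta=K\sigma$, and $\log(1/(K\sigma))\ge\Lambda_\sigma^2/2$. If $K>\sigma^{-1/2}$, then $\Lambda_\sigma^2\le2j$, and Jensen's inequality suffices.

\medskip\noindent\emph{Large $t$.} We have $\E|F_j(\frac12+z)|^2=\prod_{\log p\le K}(1+p^{-1-2\sigma})\le C(K\wedge\sigma^{-1})$. By \eqref{upper},
\[
\int_K^{2K}\omega_\sigma\,dm_\sigma\le Ce^{\sqrt2\Theta_\sigma}X_j,\qquad
X_j:=K^{-19/10}\Lambda_\sigma\int_K^{2K}\frac{|F_j(\frac12+z)|^2}{\E|F_j(\frac12+z)|^2}M[G^j_\sigma]\,dt .
\]
Since $F_j$ is independent of $G^j_\sigma$, the conditional Jensen inequality allows us to drop the ratio when bounding $\E X_j^{3/4}$. Divide $[K,2K]$ into $K^2$ intervals of length $1/K$. Subadditivity of $y\mapsto y^{3/4}$ and \eqref{frac} give
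\[
\E X_j^{3/4}\le CjK^{2}\big(K^{-29/10}\big)^{3/4}=CjK^{-7/40}.
\]

\noindent\emph{Small $t$.} Let $K_0=2^{j_0}$ satisfy $K_0\le1/\sigma<2K_0$, and let $\Xi$ be the variable of Lemma \ref{small}. For $1\le j\le j_0$ and $t\in[1/K,2/K]$ we have $|z|\le3/K$ and $\omega_\sigma(t)\le2K^{29/10}$. That lemma and \eqref{upper} give
\[
\int_{1/K}^{2/K}\omega_\sigma\,dm_\sigma\le C\Xi e^{\sqrt2\Theta_\sigma}X_j',\qquad
X_j':=K^{-1/20}\cdot K\Lambda_\sigma\int_{1/K}^{2/K}M[G^j_\sigma]\,dt .
\]
By \eqref{frac}, $\E(X_j')^{3/4}\le CjK^{-3/80}$. On the remaining interval, Lemma \ref{small} gives
\[
\int_0^{1/K_0}\omega_\sigma\,dm_\sigma\le C\Xi\Lambda_\sigma\sigma^{1/20}\cdot K_0\int_0^{1/K_0}\frac{|F(\frac12+z)|^2}{|F_{j_0}(\frac12+z)|^2}\,dt .
\]
The last integrand has expectation $\prod_{\log p>K_0}(1+p^{-1-2\sigma})\le C$. So this contribution tends to zero in probability.

The bounds on $\E X_j^{3/4}$ and $\E(X_j')^{3/4}$ are summable in $j$. By subadditivity, $\sum_{j\ge J}X_j+\sum_{J\le j\le j_0}X_j'$ tends to zero in probability as $J\to\infty$, uniformly in $\sigma$. Since $\Xi<\infty$ and $\E\Theta_\sigma\le C$, this proves \eqref{tight}. \qed

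\section{Technical lemmas}\label{s:tech}

\begin{lemma}\label{coupling}
On an extension of the probability space there is a Brownian motion $B$ with the following properties for every $K=2^j$. Its increments after time $K$ are independent of the signs with $\log p\le K$, and
\[
\E\sup_{|t|\le2K}|r_{j,\sigma}(t)|\le C/K\qquad(0\le\sigma\le1).
\]
\end{lemma}

\begin{proof}
Divide each $(K,2K]$ into $K^5$ intervals $J$ of length $K^{-4}$, with left endpoints $v_J$. By \eqref{pnt}, the sum $\xi_J:=\sum_{\log p\in J}\ep_p/\sqrt p$ has variance $\int_Jdv/v+O(e^{-c\sqrt K})$. Its coefficients are at most $e^{-K/2}$. Apply \eqref{be} and then rescale the Gaussian variable. This gives a centred Gaussian $\gamma_J$ of variance $\int_Jdv/v$ such that
\[
\E|\xi_J-\gamma_J|\le Ce^{-c\sqrt K}.
\]
Sample the increments of $B$ on $J$ from their conditional law given $\int_Jv^{-1/2}dB=\gamma_J$. Doing this independently for all intervals, and choosing $B$ independently on $[0,1]$, produces a Brownian motion with the stated independence.

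Let $\phi(t,v):=e^{-\sigma v}\cos(tv)$, and put $\Delta(t,v):=\phi(t,v)-\phi(t,v_J)$ for $v\in J$. Then
\[
\frac{r_{j,\sigma}(t)}{\sqrt2}=\sum_J(\xi_J-\gamma_J)\phi(t,v_J)
+\sum_{K<\log p\le2K}\frac{\ep_p\Delta(t,\log p)}{\sqrt p}-\int_K^{2K}\Delta(t,v)\frac{dB(v)}{\sqrt v}.
\]
The supremum of the first term has expectation at most $CK^5e^{-c\sqrt K}\le C/K$. Let $h(t)$ be either of the other two terms. For $|t|\le2K$ and $K\le v\le2K$ we have $|\partial_v\phi|+|\partial_v\partial_t\phi|\le CK^2$, so $|\Delta|+|\partial_t\Delta|\le CK^{-2}$. By orthogonality, $\E[h(t)^2+h'(t)^2]\le CK^{-4}$. Sobolev's inequality now gives
\[
\E\sup_{|t|\le2K}h(t)^2\le C\int_{-2K}^{2K}\E[h(t)^2+h'(t)^2]\,dt\le CK^{-3}.\qedhere
\]
\end{proof}

The next lemma quantifies the smallness of the Rademacher product near the real axis, an effect that also plays a role in \cite{H20,Ath}.

\begin{lemma}\label{small}
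There is an almost surely finite variable $\Xi$ such that for all $j\ge1$, with $K=2^j$,
\[
|F_j(\tfrac12+z)|^2\le\Xi K^{-19/20}\qquad\text{whenever }\re z\ge0\text{ and }|z|\le3/K .
\]
\end{lemma}

\begin{proof}
For such $z$ we have $|p^{-2z}-1|\le6(\log p)/K$. So \eqref{pnt} gives $\re\sum_{\log p\le K}p^{-1-2z}=\log K+O(1)$. By \eqref{taylor} and the power series of $p^{-z}$,
\[
\log|F_j(\tfrac12+z)|^2\le2\Omega_j-\log K+C,\qquad
\Omega_j:=\sum_{r\ge0}\frac{3^r}{r!}\Big|\sum_{\log p\le K}\frac{\ep_p}{\sqrt p}\Big(\frac{\log p}K\Big)^r\Big| .
\]
By Khintchine's inequality, each inner sum has $L^4$ norm at most $C\sqrt j$. Hence $\E\Omega_j^4\le Cj^2$ and $\P(\Omega_j>\frac1{40}\log K)\le Cj^{-2}$. The Borel--Cantelli lemma completes the proof.
\end{proof}

\end{document}
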